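\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nilsystems and sum-product patterns of matrices]{Nilsystems, sparse progressions and $\{X,Y,X+Y,XY,YX\}$ patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a matrix version of the theorem on monochromatic quadruples $\{x,y,x+y,xy\}$. For every finite coloring of $\N$ and every $d$, there is a Zariski dense set of pairs of $d\times d$ matrices $X,Y$ such that all entries of $X$, $Y$, $X+Y$, $XY$ and $YX$ have one color. The same holds for the coordinates of $x$, $y$, $x+y$ and $xy$ in the Gaussian integers, the quaternions and integral group rings. The proof is ergodic, and for $d=1$ it gives a short new proof of the scalar theorem. We also disprove two conjectures of Bergelson and Moreira on notions of largeness in $\N$. In particular, a double central set need not contain a pair $\{x+y,xy\}$.
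\end{abstract}
\maketitle

\section{Introduction}

By Schur's theorem, every finite coloring of $\N=\{1,2,\dots\}$ has a monochromatic triple $\{x,y,x+y\}$, and also one of the form $\{x,y,xy\}$. Hindman \cite{Hindman} asked whether the same $x$ and $y$ can serve for both. Bergelson and Moreira \cite{BM1,BM2} related this problem to measure preserving actions of affine semigroups. They found monochromatic pairs $\{x+y,xy\}$ in countable fields, and pointed out an obstacle in $\Z$: its affine semigroup is not amenable.

The full quadruple was then found in prime fields by Green and Sanders \cite{GS} and in $\Q$ by Bowen and Sabok \cite{BS}. Alweiss \cite{Alweiss} treated all subset sums and subset products of any number of rationals. In $\N$, Moreira \cite{Moreira} obtained $\{x,x+y,xy\}$; see \cite{Richter,RT} for density theorems and \cite{DN,ZZ} for related infinite patterns. Hindman's conjecture in $\N$, for any number of variables, was proved in a recent preprint of OpenAI \cite{OpenAI}.

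In that theorem each member of the pattern is either a sum or a product of the variables. If the variables are matrices, or elements of another ring of finite rank, the two operations are mixed, because each coordinate of a product is a \emph{sum of products}. We show that the theorem on quadruples survives.

\begin{theorem}\label{thm_matrix}
Let $d\in\N$ and let $\N=C_1\cup\dots\cup C_r$. The pairs $(X,Y)$ of $d\times d$ matrices for which all entries of
$$X,\qquad Y,\qquad X+Y,\qquad XY,\qquad YX$$
lie in one cell of the partition form a Zariski dense set.
\end{theorem}

Thus one can also require, for instance, that the entries of $X$ and $Y$ be distinct, that both matrices be nonsingular and, if $d\ge2$, that $XY\neq YX$. Theorem \ref{thm_matrix} is a special case of a result on bilinear forms.

\begin{definition}\label{def_separated}
A bilinear form in $x_1,\dots,x_d$ and $y_1,\dots,y_d$ is \emph{monic} if it can be written as
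$$x_{a_1}y_{b_1}+c_2x_{a_2}y_{b_2}+\dots+c_hx_{a_h}y_{b_h}$$
with $h\ge2$, $a_1<\dots<a_h$, and with $c_l\in\Z\setminus\{0\}$ and $b_l\neq b_1$ for $l\ge2$. A family of polynomials, each having a designated first term, is \emph{separated} if distinct members with the same first term have no other term in common.
\end{definition}

\begin{theorem}\label{thm_bilinear}
Let $\mathcal B$ be a finite separated family of monic bilinear forms and let $\mathcal C\subset\Z$ be finite. For every finite coloring of $\N$ there is a Zariski dense set of $(x,y)\in\N^d\times\N^d$ for which the numbers
$$x_a,\quad y_b,\quad x_a+cy_b,\quad x_ay_b,\quad B(x,y)\qquad(1\le a,b\le d,\ c\in\mathcal C,\ B\in\mathcal B)$$
all have the same color.
\end{theorem}

Suppose that a ring has a $\Z$-basis $(e_g)$ indexed by a nontrivial finite group, with $e_1=1$ and with $e_ge_h$ a nonzero multiple of $e_{gh}$. If $e_1$ is listed first, the coordinates of $xy$ are monic forms with distinct first terms. So all coordinates of $x$, $y$, $x+y$, $x-y$ and $xy$ can be made monochromatic. This covers $\Z[i]$, the quaternions with integer coordinates and the group rings of finite groups.

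The main step is Theorem \ref{thm_main}, which gives many polynomials the color of their first term simultaneously. The difficulty is that a product $Az$ lies in the sparse progression $A\Z$, where the coloring may be atypical, while $Az+u$ does not. We first show that, up to a small error, the part of a cell $C$ lying in any progression whose modulus has few and large prime factors is contained in one fixed set $H$ built from nilsystems. Recurrence in a nilpotent group then moves $Az+u$ into $H$. Finally we place $Az+u$ in a new sparse progression on which $C$ has positive density inside $H$.

Three ideas in this scheme appear in \cite{OpenAI}: modelling the colors of sums by nilsequences, lifting non-integral shifts to a common nilpotent group, and nesting the blocks of variables. The selection of blocks by cardinality is due to Alweiss \cite{Alweiss}, the successive choice of multipliers goes back to Moreira \cite{Moreira}, and logarithmic averages were brought to the problem by Richter \cite{Richter}. The new device is to take weak limits along arbitrary sparse progressions inside a single measure preserving system, and to fix the variables one at a time. It replaces the divisor weights, the concatenation theorem and the quantitative equidistribution used in \cite{OpenAI}. We use no result of that paper.

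\begin{remark}
Our theorems contain the case of two variables in \cite{OpenAI}, but not the general case. The family $\{x+y,\ x+y+z\}$ is not separated, and our argument does not apply to it.
\end{remark}

Bergelson and Moreira proposed a different route to $\{x+y,xy\}$ in $\N$. They conjectured that such pairs lie in every double central ($DC$) set, and in every set of positive lower density that is piecewise syndetic for both operations \cite[Conjectures 6.5 and 6.4]{BM2}. Both conjectures are false.

\begin{theorem}\label{thm_counter}
Each of the following classes has a member that contains no pair $\{x+y,xy\}$ with $x,y\in\N$:
\begin{enumerate}
\item the $DC$ subsets of $\N$;
\item the subsets of $\N$ of density $1/2$ that are additively piecewise syndetic and multiplicatively thick.
\end{enumerate}
\end{theorem}

Section \ref{sec_prelim} sets up the measure preserving system and collects facts about nilsystems. Section \ref{sec_limits} studies limits along sparse progressions, and Section \ref{sec_recurrence} contains the recurrence result. Theorems \ref{thm_matrix} and \ref{thm_bilinear} are proved in Section \ref{sec_main}. In Section \ref{sec_large} we prove Theorem \ref{thm_counter} and state a conjecture.

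\section{Preliminaries: logarithmic means, nilsystems, tame functions}\label{sec_prelim}

Fix a non-principal ultrafilter on $\N$. For bounded $f:\Z\to\R$, let $\E_nf(n)$ be the limit of $\frac1{\log N}\sum_{n=1}^Nf(n)/n$ along it. This mean defines a probability measure $\mu$ on the Baire sets of $\beta\Z$, invariant under $T:z\mapsto z+1$. We identify subsets of $\Z$ with their closures and extend affine maps to $\beta\Z$ by continuity. Any countably many Baire functions live on a compact metrizable factor, and ergodic decompositions are taken in such factors.

A \emph{progression} is a set $P=b+q\Z$ with modulus $q\in\N$. Put $\nu_P=q1_P$ and $d\mu_P=\nu_P\,d\mu$. The logarithmic mean satisfies
\begin{equation}\label{eq_dilation}
\int f(qz+b)\,d\mu(z)=\int f\,d\mu_P.
\end{equation}
A \emph{weight} is a periodic function $\omega\ge0$ with $\int\omega\,d\mu=1$. We write
$$\rho(q)=\sum_{p\mid q,\ p\text{ prime}}\frac1p,\qquad\rho(P)=\rho(q).$$
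If $\rho(q)$ is small enough, then $q$ is coprime to any given nonzero integer. An integer is \emph{$w$-smooth} if it has no prime factor above $w$, and \emph{$w$-rough} if it has no prime factor up to $w$.

Fix $k\in\N$. By a \emph{nilsystem} we mean an ergodic translation on a nilmanifold of step at most $k$. Its \emph{period} $M$ is the number of connected components, and its $q$-th power is ergodic when $\gcd(q,M)=1$. Let $\ZZ$ denote the Host--Kra factor of order $k$. We use the following standard facts; see \cite{HK,HKbook,Leibman05} and, for (N4), also \cite[Section 4]{BHK}.

\begin{enumerate}
\item[(N1)] A nilsystem of period $M$ is isomorphic to the translation by $a$ on $\tau^{-1}(\Z)/\Gamma$. Here $\Gamma$ is a lattice in a connected, simply connected nilpotent Lie group $G$ of step at most $k$, and $\tau:G\to\R$ is a homomorphism with $\tau(a)=1$ and $\tau(\Gamma)=M\Z$. The flow $(a^t)$ on $G/\Gamma$ is minimal. (The acting group can be taken to be $G_0\rtimes\Z$ with $G_0$ connected and simply connected. Take $G=G_0\rtimes\R$; the flow is the suspension.)
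\item[(N2)] Every ergodic measure for a translation on a nilmanifold is the Haar measure of an orbit closure, which is a sub-nilmanifold. Factors of nilsystems, ergodic joinings of finitely many of them, and ergodic components of their powers are nilsystems.
\item[(N3)] In an ergodic system, $\ZZ$ is the largest factor that is an inverse limit of nilsystems. In general, a function is $\ZZ$-measurable if and only if it is so on almost every ergodic component.
\item[(N4)] Let $K<k$, let $n_0,\dots,n_K$ be distinct integers, and let $f_0,\dots,f_K$ be bounded, with one of them orthogonal to $L^2(\ZZ)$. Then
$$\lim_{N\to\infty}\frac1N\sum_{y=1}^N\Big|\int\prod_{i=0}^KT^{n_iy}f_i\,d\mu\Big|=0.$$
\end{enumerate}

\begin{definition}
A real function $\psi\in L^\infty(\mu)$ is \emph{tame} if almost every ergodic component of the factor that it generates is a nilsystem. It is \emph{$w$-tame} if almost all these nilsystems have $w$-smooth period. A set is tame, or $w$-tame, if its indicator is.
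\end{definition}

By removing an invariant set of arbitrarily small measure, one can make any tame set $w$-tame for some $w$.

\begin{lemma}\label{lem_tame}\
\begin{enumerate}
\item Periodic functions are tame. So is every bounded function measurable with respect to the factor generated by finitely many tame functions.
\item If $\psi$ is tame, $q\in\N$ and $b\in\Z$, then $\psi(qz+b)$ is tame. So is the function equal to $\psi((z-b)/q)$ on $b+q\Z$ and to $0$ elsewhere.
\item The tame functions form a dense subspace of $L^2(\ZZ)$.
\item If $\psi$ is tame, then $\int\psi\,d\mu_P\to\int\psi\,d\mu$ as $\rho(P)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (N2). By \eqref{eq_dilation}, the two functions in (2) live on the $q$-th power of the factor generated by $\psi$ and on the tower of height $q$ over it. The tower over the nilsystem in (N1) is the translation by $a^{1/q}$ on $\tau^{-1}(\frac1q\Z)/\Gamma$. So (2) also follows from (N2).

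Part (3) is a form of \cite[Proposition 3.1]{CFH}, and we recall the argument. Tame functions are $\ZZ$-measurable by (N3). Let $f$ be $\ZZ$-measurable with $|f|\le1$, realized on a compact metric system $X$. Let $\mathcal N$ be the set of sequences $(\Psi(a^nx))_{n\in\Z}$ with $\Psi$ Lipschitz on some $G/\Gamma$ as in (N1), $a\in G$ and $x\in G/\Gamma$. There are only countably many such nilmanifolds, so $\mathcal N$ is $\sigma$-compact. Code functions $\phi$ on $X$ as upper limits of sequences from a countable dense subset of $C(X,[-1,1])$. Consider the pairs $(\xi,\phi)$ such that $\xi$ is ergodic, $\|f-\phi\|_{L^2(\xi)}<\eps$, and $(\phi(T^nx))_n\in\mathcal N$ for $\xi$-almost every $x$. They form a Borel set, and by (N3) almost every ergodic component $\xi$ occurs in one. The Jankov--von Neumann theorem gives a measurable choice $\xi\mapsto\phi_\xi$. These functions combine into a tame function within $\eps$ of $f$.

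For (4), let $q$ be the modulus of $P$. The conditional expectations of $\psi$ on the $T^q$-invariant sets and on the $T$-invariant sets agree outside the invariant set where the period is not coprime to $q$. The measure of that set tends to $0$, and $\mu_P=\mu$ on $T$-invariant sets.
\end{proof}

By (2), (3) and \eqref{eq_dilation}, if $f$ is orthogonal to $L^2(\ZZ)$, then so is $f(qz+b)$.

\section{Auxiliary results involving limits along progressions}\label{sec_limits}

Let $C\subset\N$, let $(P_n)$ be progressions with $\rho(P_n)\to0$, and let $\mathcal U$ be a non-principal ultrafilter on $\N$. By Lemma \ref{lem_tame}(4), for tame $\psi\ge0$ the limit of $\int_C\psi\,d\mu_{P_n}$ along $\mathcal U$ lies between $0$ and $\int\psi\,d\mu$. Hence there is a $\ZZ$-measurable function $0\le g\le1$ with
\begin{equation}\label{eq_limit}
\lim_{n\to\mathcal U}\int_C\psi\,d\mu_{P_n}=\int g\psi\,d\mu\qquad\text{for every tame }\psi.
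\end{equation}
We call any such $g$ a \emph{limit of $C$}. A bounded number of limits account for the behavior of $C$ on all progressions with small $\rho$.

\begin{lemma}\label{lem_hull}
Let $C\subset\N$, let $\omega$ be a weight and let $\eta,\eps>0$. There are limits $g_1,\dots,g_N$ of $C$ with $N\le1/\eta$, numbers $w,\rho_0>0$ and a $w$-tame set $H$ such that
\begin{enumerate}
\item $\mu\big(H\setminus\bigcup_l\{g_l\ge\eta\}\big)\le\eps$;
\item $\int_{C\setminus H}\omega\,d\mu_P\le3\eta$ for every progression $P$ with $\rho(P)\le\rho_0$.
\end{enumerate}
\end{lemma}

We call $H$ an \emph{$\eta$-hull} of $C$ for $\omega$, and $\rho_0$ its \emph{threshold}.

\begin{proof}
Choose limits one after another, for as long as the new set $\{g_l\ge\eta\}$ increases the $\omega\,d\mu$-measure of the union by more than $\eta$. This stops after $N\le1/\eta$ steps. If $U$ is the union, then every limit $g$ satisfies $\int_{U^c}\omega g\,d\mu\le2\eta$. By Lemma \ref{lem_tame}, there is a set $H$, $w$-tame for some $w$, with $\mu(H\triangle U)<\min(\eps,\eta/\|\omega\|_\infty)$. Then (1) holds, and $\int_{H^c}\omega g\,d\mu<3\eta$ for every limit $g$. If (2) failed along a sequence with $\rho(P_n)\to0$, then \eqref{eq_limit} with $\psi=\omega1_{H^c}$ would contradict this.
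\end{proof}

The convergence in \eqref{eq_limit} also holds inside correlations of linear forms in two variables.

\begin{lemma}\label{lem_realize}
Let $K<k$. For $0\le i\le K$ let $L_i(z,y)=A_iz+t_iy+B_i$ have integer coefficients, with $A_i>0$ and with distinct slopes $t_i/A_i$. For bounded $h:\Z\to\R$ and $f_i\in L^\infty(\mu)$ put
$$I(f_0,\dots,f_K)=\E_y\,h(y)\int\prod_{i=0}^Kf_i(L_i(z,y))\,d\mu(z).$$
If $g$ is as in \eqref{eq_limit}, then
$$\lim_{n\to\mathcal U}I(1_C\nu_{P_n},f_1,\dots,f_K)=I(g,f_1,\dots,f_K).$$
\end{lemma}

\begin{proof}
We may assume that $h,f_1,\dots,f_K$ are bounded by $1$. We make three observations.

First, $I=0$ if some $f_i$ is orthogonal to $L^2(\ZZ)$. Indeed, put $A=\prod A_i$ and $y=Ay'+y_0$. For fixed $y_0$, the $i$-th factor is the translate by $(t_iA/A_i)y'$ of the function $f_i(A_iz+t_iy_0+B_i)$, and (N4) applies.

Second, let $i\ge1$ and $\Delta=A_it_0-A_0t_i\ne0$. If the modulus $q$ of $P$ is coprime to $A_i\Delta$, then
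\begin{equation}\label{eq_small}
\E_y\int\nu_P(L_0)\,|f(L_i)|\,d\mu(z)\le A_i\|f\|_1
\end{equation}
for every bounded $f$. Indeed, $A_iL_0-A_0L_i-\Delta y$ is constant, so the condition $L_0\in P$ reads $A_0L_i+\Delta y\equiv c\pmod q$ for some $c$. By \eqref{eq_dilation}, the integral is at most
$$A_i\int|f(v)|\;q1_{A_0v+\Delta y\equiv c\ (q)}\,d\mu(v),$$
and averaging over $y$ gives \eqref{eq_small}. The same bound holds with $g$ in place of $\nu_P$.

Third, if $f_1,\dots,f_K$ are tame, then there is a tame $\psi$ with $I(f_0,\dots,f_K)=\int f_0\psi\,d\mu$ for all $f_0$. To see this, substitute $v=L_0(z,y)$ using \eqref{eq_dilation}. The inner integral becomes $\int f_0\psi_y\,d\mu$, where $\psi_y$ is the product of a function of period $A_0$ and functions $\tilde f_i(A_iv+b_{i,y})$. Here $b_{i,y}\in\Z$, and $\tilde f_i(v)=f_i(v/A_0)$ on $A_0\Z$ and $0$ elsewhere. Up to translation, only finitely many such functions occur. So the uniformly bounded functions $\psi_y$ all belong to one factor generated by finitely many tame functions. The weak mean $\psi=\E_yh(y)\psi_y$ belongs to that factor as well.

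By the third observation and \eqref{eq_limit}, the lemma holds for tame $f_1,\dots,f_K$. In general, write each $f_i$ as the sum of a tame function bounded by $1$, a bounded function orthogonal to $L^2(\ZZ)$, and a bounded function of small $L^1$ norm. Replace the $f_i$ by their tame parts one at a time. By the first two observations, the resulting error is small, uniformly for large $n$.
\end{proof}

\section{Recurrence along non-integral shifts}\label{sec_recurrence}

Adding $u$ to $Az$ amounts to adding the fraction $u/A$ to $z$. In this section we show that tame sets are recurrent under several such shifts at once. We use Leibman's theorem \cite{Leibman98} in the following form. If invertible measure preserving maps $R_1,\dots,R_K$ of a probability space generate a nilpotent group, $B$ has positive measure and $e\in\N$, then $B\cap\bigcap_iR_i^{-\ell^e}B$ has positive measure for some $\ell\in\N$.

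\begin{lemma}\label{lem_uniform}
Given $K,k,e\in\N$ and $\delta>0$, there are $L\in\N$ and $\gamma_0>0$ with the following property. Let $R_1,\dots,R_K$ be bimeasurable bijections of a probability space $(Y,\nu)$ that generate a nilpotent group of step at most $k$, with $\|R_i\nu-\nu\|\le\gamma_0$ in total variation. If $\nu(B)\ge\delta$, then
$\nu\big(B\cap\bigcap_iR_i^{-\ell^e}B\big)\ge\gamma_0$ for some $1\le\ell\le L$.
\end{lemma}

\begin{proof}
Otherwise take a counterexample for each pair $(L,\gamma_0)=(n,1/n)$. The free $k$-step nilpotent group $\mathcal G$ on $K$ generators acts on each of them. Consider the laws of $(1_B(gy))_{g\in\mathcal G}$ on $\{0,1\}^{\mathcal G}$. A weak limit of these laws is shift invariant. It contradicts Leibman's theorem for the cylinder set on which the coordinate at the identity equals $1$.
\end{proof}

The next lemma is a counterpart, for measure preserving systems, of the lifting step in \cite{OpenAI}.

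\begin{lemma}\label{lem_lift}
For $1\le i\le K$ let $(Z_i,T_i)$ be a nilsystem of period $M_i$, and let $A_i\in\N$ and $u_i,n_i\in\Z$ satisfy $u_i\equiv A_in_i\pmod{M_i}$. Let $T_0$ be the rotation by $1$ on $Z_0=\Z/W\Z$, put $A_0=1$, and let $\xi$ be an ergodic measure for $\prod_{i=0}^KT_i^{A_i}$.

Then there are a probability space $Y$, a map $(\pi_0,\dots,\pi_K):Y\to\prod Z_i$ with law $\xi$, and invertible measure preserving maps $R_1,\dots,R_K$ of $Y$ that generate a nilpotent group of step at most $k$, such that
$$\pi_i\circ R_i=T_i^{u_i}\circ\pi_i\qquad\text{and}\qquad\pi_0\circ R_i=\pi_0+n_i.$$
\end{lemma}

\begin{proof}
Represent $Z_i$ by $(G_i,\Gamma_i,\tau_i,a_i)$ as in (N1), with $G_0=\R$ and $\Gamma_0=W\Z$. By (N2), after conjugating the lattices we may assume that $\xi$ is the Haar measure on the orbit closure of the base point under $s=(a_i^{A_i})_i$. The orbit closure of this point under the flow $(s^t)$ is $G/\Gamma$, where $G\subset\prod G_i$ is a connected closed subgroup containing the flow and $\Gamma=G\cap\prod\Gamma_i$ is a lattice in $G$.

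Let $p_i:G\to G_i$ be the projections and put $\tau=p_0$. The homomorphism $\tau_ip_i-A_i\tau$ vanishes on the flow and is integer valued on $\Gamma$. It is therefore integer valued on $G$, and hence zero. Also, $\xi$ is the Haar measure of $\tau^{-1}(\Z)/\Gamma$, since points of this set are approached by the flow at times close to integers.

The flow on $G_i/\Gamma_i$ is minimal, so $p_i$ is onto. As $p_i(\Gamma)\subset\Gamma_i$, the map $p_i$ is defined over $\Q$ in logarithmic coordinates. It thus maps the rational elements of $G$ onto those of $G_i$. Since $u_i-A_in_i\in M_i\Z$, we can choose a rational $\beta_i\in G$ with
$$p_i(\beta_i)\in\Gamma_i\qquad\text{and}\qquad\tau_i(p_i(\beta_i))=u_i-A_in_i.$$
Put $\alpha_i=s^{u_i/A_i}$. Then $p_i(\alpha_i)=a_i^{u_i}$ and $\tau(\alpha_i)-\tau(\beta_i)=n_i$.

The group generated by $\Gamma$ and the $\beta_i$ contains $\Gamma$ with finite index; see \cite[Chapter 5]{CG}. Hence some subgroup $\Gamma'$ of finite index in $\Gamma$ is normalized by every $\beta_i$. Let $Y=\tau^{-1}(\Z)/\Gamma'$ with its Haar measure, let $\pi_i$ be induced by $p_i$, and define
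$$R_i(y\Gamma')=\alpha_iy\beta_i^{-1}\Gamma'.$$
This map is an automorphism followed by a translation, so it preserves the measure. The group generated by the $R_i$ is a quotient of a subgroup of $G\times G$. The two required identities follow from the choice of $\alpha_i$ and $\beta_i$.
\end{proof}

\begin{proposition}\label{prop_rec}
Given $K,k,e\in\N$ and $0<\delta\le1$, there are $L\in\N$ and $0<\gamma<1$ with the following property. Let $\omega$ be a weight with a $w$-smooth period $W$, and let $P$ be a progression with $w$-rough modulus. For at most $K$ indices $i$, let $H_i$ be a $w$-tame set, let $B_i,u_i\in\Z$, and let $A_i=A_i^\flat A_i^\sharp$ be a product of positive integers. Assume that
\begin{enumerate}
\item $A_i^\sharp$ is $w$-rough and $A_i^\flat\mid u_i$;
\item $\|T^{\theta_i}\omega-\omega\|_1\le\gamma$, where $\theta_i$ is the residue of $u_i/A_i$ modulo $W$.
\end{enumerate}
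Let $E$ satisfy $\int_E\omega\,d\mu_P\ge\delta$, with $A_iz+B_i\in H_i$ for all $z\in E$ and all $i$. Then for some $1\le\ell\le L$,
$$\int_E\omega(z)\prod_i1_{H_i}(A_iz+B_i+\ell^eu_i)\,d\mu_P(z)\ge\gamma.$$
\end{proposition}

\begin{proof}
Take $L,\gamma_0$ from Lemma \ref{lem_uniform} for $\delta/4$, and put $\gamma=\delta^2\gamma_0/(8L)$. By \eqref{eq_dilation} we may absorb the modulus of $P$ into the $A_i^\sharp$ and assume that $P=\Z$.

Consider the factor generated by $1_E$, by $z\bmod W$, and by the sequences
$$\big(1_{H_i}(A_iz+B_i+n)\big)_{n\in\Z}.$$
The weight $\omega$ has integral $1$ on each of its ergodic components. So the components on which $\omega1_E$ has integral at least $\delta/2$ have total mass at least $\delta/2$. Fix a typical one.

The map $T$ shifts the $i$-th sequence by $A_i$. By \eqref{eq_dilation}, the law of this sequence on our component is an ergodic component for the $A_i$-th power of the factor generated by $1_{H_i}$. It is therefore absolutely continuous with respect to an ergodic component of that factor, which is a nilsystem $Z_i$ of $w$-smooth period $M_i$. We regard $H_i$ as a subset of $Z_i$. The joint law of $z\bmod W$ and the sequences is then a measure $\xi$ as in Lemma \ref{lem_lift}.

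Choose $n_i$ with $A_i^\sharp n_i\equiv u_i/A_i^\flat\pmod{M_iW}$, and take $Y$ and $R_i$ from that lemma. Let $\nu$ be the measure on $Y$ with density $\omega\circ\pi_0$. Since $n_i\equiv\theta_i\pmod W$, we have $\|R_i\nu-\nu\|\le\gamma_0$.

Let $\phi$ be the conditional expectation of $1_E$ on $\prod Z_i$, lifted to $Y$, and let $B=\{\phi\ge\delta/4\}$. Then $\nu(B)\ge\delta/4$, and $B\subset\bigcap_i\pi_i^{-1}H_i$ up to a null set. By Lemma \ref{lem_uniform}, for some $\ell\le L$,
$$\int\phi\prod_i1_{H_i}\circ T_i^{\ell^eu_i}\circ\pi_i\,d\nu\ \ge\ \frac\delta4\,\nu\Big(B\cap\bigcap_iR_i^{-\ell^e}B\Big)\ \ge\ \frac{\delta\gamma_0}4.$$
The left side is the required integral, taken over our component. Summing over $\ell\le L$ and integrating over the components completes the proof.
\end{proof}

\section{Monochromatic sums of products}\label{sec_main}

Write $[n]=\{1,\dots,n\}$ and $u_J=\prod_{j\in J}u_j$, and similarly for other indexed quantities. Consider a polynomial
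$$F=u_{J_1}+c_2u_{J_2}+\dots+c_hu_{J_h}\qquad(h\ge2,\ c_l\in\Z\setminus\{0\},\ \emptyset\ne J_l\subset[n])$$
and put $m_l=\max J_l$. We call $F$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $m_1>m_2>\dots>m_h$, and $m_h>i$ for every $i\in J_1\setminus\{m_1\}$;
\item[(A2)] $J_l\cap J_1=\emptyset$ and $|J_l|>|J_1|$ for every $l\ge2$.
\end{enumerate}

\begin{theorem}\label{thm_main}
Let $\F$ be a finite separated family of admissible polynomials, and let $\N=C_1\cup\dots\cup C_r$. There is a Zariski dense set of $u\in\N^n$ such that, for every $F\in\F$, the number $F(u)$ lies in the same cell as its first term $u_{J_1}$.
\end{theorem}

Assume $\F\ne\emptyset$. Let $\F_m$ consist of the $F\in\F$ with $m_1=m$, and let $c_*$ bound the absolute values of all coefficients. The solution will have the form
\begin{equation}\label{eq_u}
u_j=V\lambda_jz_j,\qquad\lambda_j=\prod_{m=j+1}^n\lambda_{j,m}.
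\end{equation}
The integer $V$ is fixed and highly divisible. The bounded \emph{multiplier} $\lambda_{j,m}$ provides recurrence for $\F_m$. The numbers $z_1,z_2,\dots,z_n$ are rough, and are chosen in this order.

\subsection{Choosing the constants}

We treat the pairs $(j,m)$ with $1\le j<m\le n$ in order of decreasing $m$ and, for fixed $m$, of increasing $j$. Put $\delta_{0,m}=1$ for all $m$, and
$$K_m=|\F|\prod_{m'>m}\ \prod_{i<m'}L_{i,m'},\qquad\eta_{j,m}=\frac{\delta_{j-1,m}}{6K_mr^{K_m}}.$$
Choose $e_{j,m}$ so that $2^{e_{j,m}}$ exceeds $c_*$ times the product of the numbers $L_{i,m'}^{e_{i,m'}}$ over all earlier pairs. Let $L_{j,m}$ and $\gamma_{j,m}$ be given by Proposition \ref{prop_rec} for $(K,k,e,\delta)=(K_m,K_m+1,e_{j,m},\eta_{j,m})$, and put
$$\delta_{j,m}=\tfrac18\,\eta_{j,m}^{2K_m}\gamma_{j,m}.$$
The numbers $\eta_{j,m}$ decrease with $j$. Whenever we deal with $\F_m$, the step is $k=K_m+1$.

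The \emph{possible values} of $\lambda_{j,m}$ are the numbers $\ell^{e_{j,m}}$ with $1\le\ell\le L_{j,m}$. They have the following uniqueness property.
\begin{enumerate}
\item[(U)] Fix a set of pairs and a sign for each of them. The value of $c\prod\lambda_{j,m}^{\pm1}$, where $c$ is an integer with $0<|c|\le c_*$, determines $c$ and the multipliers involved.
\end{enumerate}
Indeed, at the last pair where two representations differ, the ratio of the two multipliers has numerator or denominator at least $2^{e_{j,m}}$. The coefficients and the earlier pairs cannot make up for this.

Finally, put
$$\beta=\prod_{j<m}\frac{\delta_{j,m}}{L_{j,m}},\qquad\gamma_*=\min_{j<m}\gamma_{j,m},\qquad N_0=\lceil2/\gamma_*\rceil.$$
All these constants depend only on $\F$ and $r$.

\subsection{Dealing with the small primes}

The $z_j$ must avoid the small primes, and the residues allowed for them must be almost invariant under our shifts. Let $w$ be a large integer, specified below, and put $V=(w!)^2$. We define finite multisets $\Omega_1,\dots,\Omega_n$ of units of the ring $\prod_p\Z/p\Z$.

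Given $\Omega_1,\dots,\Omega_{m-1}$, let $\Theta_m$ be the list, with repetitions, of the elements
\begin{equation}\label{eq_theta}
\Big(c_lV^{|J_l|-|J_1|}\frac{\lambda_{J_l}}{\lambda_{J_1}}\Big)\cdot\frac{\zeta_{J_l}}{\zeta_{J_1\setminus\{m\}}}.
\end{equation}
Here $F\in\F_m$, $l\ge2$, the multipliers take all possible values, and $\zeta_i\in\Omega_i$ for $i<m$. Put
$$\Omega_m=\Big\{\zeta+\sum_{\theta\in\Theta_m}n_\theta\theta\ :\ 0\le n_\theta<N_0\Big\},$$
for a base point $\zeta$ to be chosen.

The sizes of these multisets do not depend on $w$. So we can fix $w$ larger than all of them, and larger than $c_*$, $\prod L_{j,m}^{e_{j,m}}$ and $48n/\beta^2$. By (A2), the bracket in \eqref{eq_theta} is an integer divisible by $w!$. Take $\zeta=1$ at the primes $p\le w$. At each $p>w$, choose $\zeta$ so that no element of $\Omega_m$ vanishes, which is possible since $|\Omega_m|<p$. Then $\Omega_m$ consists of units.

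Next we choose $w=w_n\le w_{n-1}\le\dots\le w_1$. Given $w_m$, put
$$W_m=\prod_{p\le w_m}p,\qquad\omega_m=\frac1{|\Omega_m|}\sum_{\zeta\in\Omega_m}\nu_{\zeta+W_m\Z},\qquad\sigma_m=\frac4{\beta w_m}.$$
Then $3n\sigma_m\le\beta/4$, and
\begin{equation}\label{eq_invariant}
\|T^\theta\omega_m-\omega_m\|_1\le2/N_0\le\gamma_*\qquad\text{for all }\theta\in\Theta_m.
\end{equation}
Let $\mathcal W_m$ be the finite set of weights that are averages of $|\Omega_m|$ functions $\nu_P$ of modulus at most $V^{n+1}W_m$. For each cell $C$, each $\omega\in\mathcal W_m$ and each $j<m$, fix an $\eta_{j,m}$-hull of $C$ for $\omega$, using Lemma \ref{lem_hull} with
$$\eps=\eps_m:=\frac{\gamma_*\beta}{2K_mV^{n+1}W_m}.$$
Choose $w_{m-1}\ge w_m$ so that all these hulls are $w_{m-1}$-tame and all their thresholds exceed $3n\sigma_{m-1}$.

\subsection{The inductive construction}

Let $F^{(j)}$ be the sum of $u_{J_1}$ and the terms $c_lu_{J_l}$ with $l\ge2$ and $m_l\le j$. After stage $j$ we will have numbers $u_1,\dots,u_j$ as in \eqref{eq_u}. For each $m>j$ we will also have a progression $P_m$, of modulus $q_m$, and a Baire set $E_m\subset P_m\cap\N$. They will satisfy the following conditions.
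\begin{enumerate}
\item[(I1)] For $i\le j$, the number $z_i>1$ is congruent modulo $W_i$ to an element of $\Omega_i$, and $\rho(z_i)\le2\sigma_i$. The numbers $z_1,\dots,z_j,q_{j+1},\dots,q_n$ are pairwise coprime. The $q_m$ are $w_1$-rough, and $\sum_m\rho(q_m)<\sigma_1$.
\item[(I2)] $\int_{E_m}\omega_m\,d\mu_{P_m}\ge\delta_{j,m}$.
\item[(I3)] To each $F\in\F_m$ with $m_h\le j$ and each possible value of $\lambda_m$ there are attached a cell $C$ and one of the hulls $H$ of $C$ fixed above for the index $m$, with parameter at least $\eta_{j,m}$. For every $z\in E_m$, putting $u_m=V\lambda_mz$, we have
$$u_{J_1}\in C,\qquad F^{(j)}\in H\ \text{ if }j<m_2,\qquad F\in C\ \text{ if }j\ge m_2.$$
\end{enumerate}
For $j=0$, take $P_m=\Z$ and $E_m=\N$. We now carry out stage $j\ge1$.

Call $y\in P_j\cap\N$ a \emph{candidate} if the choice $z_j=y$ gives the conclusion of Theorem \ref{thm_main} for all $F\in\F_j$ and all possible values of $\lambda_j$. By (I3), the closure of the set of candidates contains $E_j$. By (I2), there is therefore a progression
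$$P'=P_j\cap(\zeta+W_j\Z),\qquad\zeta\in\Omega_j,$$
in which the set $D$ of candidates has $\mu_{P'}(D)\ge\delta_{j-1,j}$.

For $m=j+1,\dots,n$ in turn, we perform the four steps below. They fix $\lambda_{j,m}$ and shrink $D$, keeping at least the fraction $\delta_{j,m}/L_{j,m}$ of its measure. For every remaining $y\in D$, they provide new data $P_m,E_m$ that satisfy (I2) and (I3) when $z_j=y$. In particular, $\mu_{P'}(D)\ge\beta$ throughout. We abbreviate $K=K_m$, and drop the indices $(j,m)$ from $\eta,e,L,\gamma$.

\smallskip\noindent\emph{Step 1: entering the hulls.}
For $F\in\F_m$ with $m_h\le j$ and a possible value of $\lambda_m$, we have $u_{J_1}=Az$, where
$$A=A^\flat A^\sharp,\qquad A^\flat=V^{|J_1|}\lambda_{J_1}\le V^{n+1},\qquad A^\sharp=z_{J_1\setminus\{m\}}.$$
By (A1), these numbers are already determined. Consider the pairs $(F,\lambda_m)$ with $m_h=j$; there are at most $K$ of them. Pass to a subset of $E_m$ on which each of their first terms $Az$ stays in one cell $C$, and whose $\omega_m\,d\mu_{P_m}$-measure is at least $\delta_{j-1,m}r^{-K}=6K\eta$.

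By \eqref{eq_dilation} and the Chinese remainder theorem, $z\mapsto Az$ carries $\omega_m\,d\mu_{P_m}$ to a measure $\omega\,d\mu_P$, where $\omega\in\mathcal W_m$ and $P$ has modulus $A^\sharp q_m$. By (I1), $\rho(P)\le3n\sigma_{m-1}$. Attach to $(F,\lambda_m)$ the cell $C$ and its $\eta$-hull $H$ for $\omega$. By Lemma \ref{lem_hull}(2), discarding the $z$ with $Az\notin H$ costs at most $3\eta$ for each pair. We are left with a set $E\subset E_m$ such that $\int_E\omega_m\,d\mu_{P_m}\ge\eta$.

\smallskip\noindent\emph{Step 2: the linear forms.}
Write $\lambda_j=\lambda^-\lambda_{j,m}\lambda^+$, where $\lambda^-$ is the product of the multipliers already fixed, and $\lambda^+=\prod_{m'>m}\lambda_{j,m'}$. Let $i$ run over the triples $(F,\lambda_m,\lambda^+)$ such that $F\in\F_m$, $m_l=j$ for some $l\ge2$, and $\lambda_m,\lambda^+$ take possible values. There are at most $K$ triples. Call $i$ \emph{final} if $l=2$.

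Let $C_{(i)}$ and $H_i$ be the cell and the hull attached to $(F,\lambda_m)$, and write
$$F^{(j-1)}=A_iz+B_i,\qquad t_i=c_lu_{J_l\setminus\{j\}}V\lambda^-\lambda^+.$$
By Step 1 and (I3), $A_iz+B_i\in H_i$ for all $z\in E$. If $z_j=y$, then $F^{(j)}$ equals
$$L_i(z,y):=A_iz+B_i+\lambda_{j,m}t_iy.$$

The nonzero ratios $t_i/A_i$ are distinct. Indeed, $z_1,\dots,z_{j-1}$ are $w$-rough, pairwise coprime and larger than $1$, while all other factors are $w$-smooth. Since $J_1\cap J_l=\emptyset$, the ratio determines $J_1$ and $J_l$. It then determines $c_l\lambda^+/\lambda_m$, and so, by (U), each of $c_l$, $\lambda^+$ and $\lambda_m$. Since $\F$ is separated, it determines $F$.

\smallskip\noindent\emph{Step 3: recurrence.}
For $y\in D$, apply Proposition \ref{prop_rec} with the weight $\omega_m$, the progression $P_m$, the shifts $t_iy$, and with $w_{m-1}$ in place of $w$. Its hypothesis (1) holds by (I1), (A2) and the choice of $V$. Its hypothesis (2) holds by \eqref{eq_invariant}, because modulo $W_m$ the ratio $t_iy/A_i$ is one of the elements \eqref{eq_theta}, with $\lambda_{j,m}=1$.

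Some $\ell\le L$ works for all $y$ in a set $D_1\subset D$ with $\beta_1:=\mu_{P'}(D_1)\ge\mu_{P'}(D)/L$. Note that $\beta_1\ge\beta$. Fix $\lambda_{j,m}=\ell^e$ and define
$$I\big((f_i)_i\big)=\E_y\,\nu_{P'}(y)1_{D_1}(y)\int_E\omega_m(z)\prod_if_i(L_i(z,y))\,d\mu_{P_m}(z).$$
Then $I\big((1_{H_i})_i\big)\ge\gamma\beta_1$.

\smallskip\noindent\emph{Step 4: returning to the cells.}
Let $q'=W_jq_j$ be the modulus of $P'$. When $z$ and $y$ are averaged over $P_m$ and $P'$, the law of $L_i$ is $\mu_P$ for a progression $P$ of modulus $\gcd(A_iq_m,\ell^et_iq')$. By (I1) and (A2), $A_i^\sharp q_m$ is coprime to $\ell^et_iq'$. So this modulus divides $A_i^\flat$, and is at most $V^{n+1}$.

Since $\omega_m\le W_m$, removing from every $H_i$ the exceptional set in Lemma \ref{lem_hull}(1) lowers $I$ by at most
$$KW_mV^{n+1}\eps_m\le\gamma\beta_1/2.$$
Outside that set, $1_{H_i}$ is bounded by $1/\eta$ times a sum of at most $1/\eta$ limits of $C_{(i)}$. Hence there is a choice of limits $g_i$ of $C_{(i)}$ for which
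$$I\big((f_i)_i\big)\ge\tfrac12\eta^{2K}\gamma\beta_1=4\delta_{j,m}\beta_1,$$
where $f_i=g_i$ for final $i$, and $f_i=1_{H_i}$ for the other $i$.

Parametrize $P_m$ and $P'$ using \eqref{eq_dilation}. Then $I$ is a correlation as in Lemma \ref{lem_realize}: the factor $\omega_m1_E$ has slope $0$, and the other slopes are nonzero and distinct by Step 2. Apply that lemma to the final indices one after another. This replaces each $g_i$ by $1_{C_{(i)}}\nu_{Q_i}$, for a progression $Q_i$, while keeping $I\ge2\delta_{j,m}\beta_1$. Each $\rho(Q_i)$ can be taken as small as we like in terms of the previous choices. So we may assume that the moduli of the $Q_i$ are $w_1$-rough, coprime to each other and to all the numbers in (I1), and that the bound on $\sum\rho(q_m)$ persists after they are multiplied into $q_m$.

For each $y$, the conditions $z\in P_m$ and $L_i(z,y)\in Q_i$, for all final $i$, define a progression $P_m(y)$. Its modulus does not depend on $y$, and
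$$d\mu_{P_m(y)}=\prod_{i\text{ final}}\nu_{Q_i}(L_i(z,y))\,d\mu_{P_m}.$$
Let $E_m(y)$ be the set of $z\in E\cap P_m(y)$ such that $L_i(z,y)\in C_{(i)}$ for final $i$, and $L_i(z,y)\in H_i$ for the other $i$. The inner integral in $I$ is now $\int_{E_m(y)}\omega_m\,d\mu_{P_m(y)}$, which is at most $1$. So it is at least $\delta_{j,m}$ on a subset of $D_1$ of $\mu_{P'}$-measure at least $\delta_{j,m}\beta_1$. This subset is the new $D$. For $y$ in it, $P_m(y)$ and $E_m(y)$ satisfy (I2) and (I3), whatever the value of $\lambda^+$.

\smallskip\noindent\emph{Choosing $z_j$.}
After all $m>j$ have been treated, $\lambda_j$ is fixed and $\mu_{P'}(D)\ge\beta$. Let $R$ be the product of $z_1,\dots,z_{j-1}$ and the new moduli $q_{j+1},\dots,q_n$. It is coprime to $q'$. So the $y\in P'$ that share a factor with $R$ have relative density at most $\rho(R)\le3n\sigma_j\le\beta/4$.

The mean over $y\in P'$ of $\sum_{p\mid y,\ p\nmid q'}1/p$ is at most $\sum_{p>w_j}p^{-2}\le1/w_j$. Hence this sum exceeds $\sigma_j$ on a set of relative density at most $\beta/4$.

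Infinitely many $y\in D$ lie in neither exceptional set. Each of them is coprime to $W_j$, and so satisfies $\rho(y)\le\rho(q_j)+\sigma_j\le2\sigma_j$. Let $z_j>1$ be any of them, and take $P_m=P_m(z_j)$ and $E_m=E_m(z_j)$. Then (I1)--(I3) hold, and stage $j$ is complete.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Carry out stages $1,\dots,n$. Each $z_j$ is a candidate, so the conclusion holds for every $F\in\F$. At each stage there are infinitely many choices for $u_j$. Given a nonzero polynomial $\Phi$, we can therefore keep $\Phi(u_1,\dots,u_j,\cdot)$ nonzero at every stage. This proves Zariski density.
\end{proof}

It remains to make the first terms monochromatic, using a family of polynomials thin enough to be separated. Let $\ell_1<\dots<\ell_d<\ell$ be positive integers. A \emph{frame} of type $(\ell_1,\dots,\ell_d,\ell)$ consists of disjoint sets $S_1,\dots,S_d,S'_1,\dots,S'_d\subset[n]$ with $|S_a|=\ell_a$ and $|S'_b|=\ell$, whose elements appear in the following increasing order:
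\begin{enumerate}
\item the non-maximal elements of $S_1,\dots,S_d,S'_1,\dots,S'_d$, set by set;
\item the maxima of $S'_1,\dots,S'_d$;
\item the maxima of $S_d,\dots,S_1$.
\end{enumerate}
A frame is determined by its type and its union. Its \emph{keys} are the ordered pairs $(S_a\cup S'_b,\ S_{a'}\cup S'_{b'})$ with $a\ne a'$ and $b\ne b'$. Given a coloring of the subsets of $[n]$, a frame is \emph{monochromatic} if all the sets $S_a$, $S'_b$ and $S_a\cup S'_b$ have one color.

\begin{lemma}\label{lem_frames}
For all $d,r$ there are $n$ and a family of frames in $[n]$, no two of which share a key, such that every $r$-coloring of the subsets of $[n]$ makes one of them monochromatic.
\end{lemma}

\begin{proof}
By Ramsey's theorem, a large enough set has a large subset on which the color of a set depends only on its size. By Folkman's finite sums theorem, there are $\ell_1<\dots<\ell_d<\ell$ such that the sizes $\ell_a$, $\ell$ and $\ell_a+\ell$ all have one color. So there is $n_0$ such that, for every $r$-coloring, each set of $n_0$ elements contains a monochromatic frame. Only finitely many types occur. Averaging over the $n_0$-subsets of $[n]$, we find $c_0>0$, independent of $n$, such that for every coloring some type has a proportion at least $c_0$ of monochromatic frames.

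For each type $(\ell_1,\dots,\ell_d,\ell)$, sample $n^{2\ell}$ frames of that type, uniformly and independently. Whether such a frame is monochromatic depends only on the colors of sets of size less than $2\ell$, and these sets have $\exp(O(n^{2\ell-1}))$ colorings. By Chernoff's inequality and a union bound, with probability $1-o(1)$ every coloring makes a proportion at least $c_0/2$ of the samples of some type monochromatic.

Fix a key whose two sets have $s$ elements in total. A given sample has this key with probability $O(n^{-s})$, and with probability $0$ unless its type satisfies $2\ell+2\le s$. So each sample shares a key with some other sample with probability $O(n^{-2})$. By Markov's inequality, with probability $1-o(1)$ this happens for a proportion less than $c_0/2$ of the samples of each type. Delete these samples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bilinear}]
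Take the frames from Lemma \ref{lem_frames}. For each frame, substitute $x_a=u_{S_a}$ and $y_b=u_{S'_b}$ into the forms $x_a+cy_b$, with $c\in\mathcal C\setminus\{0\}$, and into the forms in $\mathcal B$. Let $\F$ be the set of all resulting polynomials. They satisfy (A1) by the order of the elements of a frame. They satisfy (A2) because $\ell_1<\dots<\ell_d<\ell$ and the forms in $\mathcal B$ are monic.

To see that $\F$ is separated, suppose that two members share their first term $u_{J_1}$ and another term $cu_J$. For a member coming from $x_a+cy_b$, all of $J_1\setminus\{\max J_1\}$ lies below $\min J$. For a member coming from $\mathcal B$ this is false, since $\max S'_{b_1}>\min J$. So the two members are of the same kind. If they are of the first kind, they are equal. If they are of the second, then $(J_1,J)$ is a key, so they come from the same frame, and they are equal because $\mathcal B$ is separated.

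Let $\Phi(x,y)$ be a nonzero polynomial. The sets in a frame are disjoint, so each substitution turns $\Phi$ into a nonzero polynomial in $u$. Use Theorem \ref{thm_main} to choose $u$ at which none of these vanishes. Give each $J\subset[n]$ the color of $u_J$, and choose a monochromatic frame. For the corresponding $x$ and $y$, the numbers $x_a$, $y_b$ and $x_ay_b$ have one color. Each $x_a+cy_b$ and each $B(x,y)$ has the color of its first term, which is the same color. Finally, $\Phi(x,y)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_matrix}]
For $d=1$, apply Theorem \ref{thm_bilinear} with $\mathcal B=\emptyset$ and $\mathcal C=\{1\}$. For $d\ge2$, order the entries of $X$ lexicographically. The forms
$$(XY)_{il}=\sum_ax_{ia}y_{al},\qquad(YX)_{il}=\sum_ax_{al}y_{ia}$$
are monic, with first terms $x_{i1}y_{1l}$ and $x_{1l}y_{i1}$. The only two with the same first term are $(XY)_{11}$ and $(YX)_{11}$, and they have no other term in common. Apply Theorem \ref{thm_bilinear} to these forms, with $\mathcal C=\{1\}$.
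\end{proof}

\section{Notions of largeness and configurations $\{x+y,xy\}$ in $\N$}\label{sec_large}

Let $\mathcal{AMI}$ be the set of minimal idempotents of $(\beta\N,+)$. Following \cite{BM2}, a set is $DC$ if it belongs to a minimal idempotent of $(\beta\N,\cdot)$ that lies in $\overline{\mathcal{AMI}}$. We use three standard facts. The set $\overline{\mathcal{AMI}}$ is invariant under dilations \cite[Theorem 5.4]{BH}. Every set containing arbitrarily long intervals belongs to some $p\in\mathcal{AMI}$. Every additive idempotent contains all the sets $q\N$.

The definition of a $DC$ set does not relate the number of dilations that it accommodates to the size of its additive gaps. Our first example exploits this.

\begin{proof}[Proof of Theorem \ref{thm_counter}(1)]
Let $(k_j)$ be a sequence that takes every value in $\N$ infinitely often. Choose positive integers $N_j$ with $N_{j+1}>(k_jN_j)^2+1$, and put
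$$E=\bigcup_j\Big((4k_j^2+1)\N\cap[N_j,k_jN_j]\Big).$$
For $k\in\N$, the set
$$(16k^2+1)\N\cap\bigcup_{j:\,k_j=2k}[N_j,2N_j]$$
belongs to some $p\in\mathcal{AMI}$, and its dilates by $1,\dots,k$ lie in $E$. By compactness, the set
$$\{p\in\overline{\mathcal{AMI}}:E/n\in p\text{ for all }n\in\N\}$$
is nonempty. It is closed and invariant under dilations, so it is a left ideal of $(\beta\N,\cdot)$. It therefore contains a minimal idempotent, and $E$ is $DC$.

Suppose that $x+y,xy\in E$, with $x\ge y$. Since $x+y\le xy+1$ and $xy\le(x+y)^2$, the two numbers lie in the same interval $[N_j,k_jN_j]$. Hence
$$y\le\frac{2xy}{x+y}\le2k_j.$$
But $4k_j^2+1$ divides $y(x+y)-xy=y^2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_counter}(2)]
We start from a set of the kind used in \cite[Theorem 6.2]{BM2}. Choose primes $p_N$ with $p_{N+1}>(N+1)p_N$, and let
$$M=\bigcup_N\{p_N,2p_N,\dots,Np_N\}.$$
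This set is multiplicatively thick. If $xy=np_N$ with $n\le N$, then we may assume that $x=ap_N$, with $a\le N$ and $y\le N<p_N$. So $ap_N<x+y<(a+1)p_N$, and $x+y\notin M$. Put
$$R=\{x+y:xy\in M\}\cup\{xy:x+y\in M\}.$$
For each $N$, the first set receives at most $N^2$ elements, all larger than $p_N$. The second set has at most $\sum_{s\in M}\min(s,2Z/s)$ elements up to $Z$, and this is $o(Z)$ because $\sum_{s\in M}1/s<\infty$. Hence $R$ has density zero, and so does $M$.

Let $E$ be the union of $M$ and the odd numbers outside $R$. It has density $1/2$ and is multiplicatively thick. It is additively piecewise syndetic, because the complement of $R$ contains arbitrarily long intervals. Suppose that $x+y,xy\in E$. One of these numbers is even, and so lies in $M$. The other then lies in $R\setminus M$, which is disjoint from $E$.
\end{proof}

We end with a statement that would contain both Theorem \ref{thm_matrix} and the theorem of \cite{OpenAI}.

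\begin{conjecture}
For all $d,k\in\N$ and every finite coloring of $\N$, there is a Zariski dense set of $k$-tuples of $d\times d$ matrices such that all entries of all sums of distinct members, and of all products of distinct members in any order, have the same color.
\end{conjecture}

\begin{thebibliography}{99}
\bibitem{Alweiss} R. Alweiss, \emph{Monochromatic sums and products over $\Q$}, arXiv:2307.08901.
\bibitem{BH} V. Bergelson and N. Hindman, \emph{Nonmetrizable topological dynamics and Ramsey theory}, Trans. Amer. Math. Soc. 320 (1990), 293--320.
\bibitem{BHK} V. Bergelson, B. Host and B. Kra, \emph{Multiple recurrence and nilsequences}, Invent. Math. 160 (2005), 261--303.
\bibitem{BM1} V. Bergelson and J. Moreira, \emph{Ergodic theorem involving additive and multiplicative groups of a field and $\{x+y,xy\}$ patterns}, arXiv:1307.6242.
\bibitem{BM2} V. Bergelson and J. Moreira, \emph{Measure preserving actions of affine semigroups and $\{x+y,xy\}$ patterns}, arXiv:1509.07574.
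\bibitem{BS} M. Bowen and M. Sabok, \emph{Monochromatic products and sums in the rationals}, Forum Math. Pi 12 (2024).
\bibitem{CFH} Q. Chu, N. Frantzikinakis and B. Host, \emph{Ergodic averages of commuting transformations with distinct degree polynomial iterates}, Proc. Lond. Math. Soc. 102 (2011), 801--842.
\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.
\bibitem{DN} M. Di Nasso, L. Luperi Baglini, R. Mennuni, M. Ragosta and A. Vegnuti, \emph{Monochromatic sums and quotients in $\N$}, arXiv:2603.03115.
\bibitem{GS} B. Green and T. Sanders, \emph{Monochromatic sums and products}, Discrete Anal. (2016), Paper No. 5.
\bibitem{Hindman} N. Hindman, \emph{Partitions and sums and products of integers}, Trans. Amer. Math. Soc. 247 (1979), 227--245.
\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.
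\bibitem{HKbook} B. Host and B. Kra, \emph{Nilpotent structures in ergodic theory}, Math. Surveys Monogr. 236, Amer. Math. Soc., 2018.
\bibitem{Leibman98} A. Leibman, \emph{Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal. 8 (1998), 853--931.
\bibitem{Leibman05} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold}, Ergodic Theory Dynam. Systems 25 (2005), 201--213.
\bibitem{Moreira} J. Moreira, \emph{Monochromatic sums and products in $\N$}, Ann. of Math. 185 (2017), 1069--1090.
\bibitem{OpenAI} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{Richter} F. K. Richter, \emph{Sums and products in sets of positive density}, arXiv:2507.00515.
\bibitem{RT} F. K. Richter and K. Tsinas, \emph{Density regularity of $\{x,x+y,xy\}$ in the integers}, arXiv:2609.30410.
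\bibitem{ZZ} H. Zhang and Y. Zhuge, \emph{Infinite sets with monochromatic sums and products}, arXiv:2612.32334.
\end{thebibliography}
\end{document}
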